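\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{coro}[thrm]{Corollary}
\newtheorem{lemm}[thrm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exam}[thrm]{Example}
\newtheorem{rema}[thrm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\nor}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\repf}{\operatorname{Rep}^{\mathrm f}}
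\DeclareMathOperator{\rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\vol}{vol}

\title[A normal subgroup theorem for $G_q$]{A normal subgroup theorem for $q$-deformations of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~46L67, Secondary~46L37, 17B37, 22D40}
\keywords{quantum group, tensor category, quantum homogeneous space, rigidity}

\begin{document}

\begin{abstract}
Let $G$ be a compact simple Lie group of rank at least two and let $0<q<1$.
We prove analogues of the theorems of Margulis and Stuck--Zimmer for the
representation category of $G_q$. A unitary tensor functor which preserves
quantum dimensions is either fully faithful or has a fusion category as its
image. More generally, every ergodic tracial extension of this category has an
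atomic base, and is either free or of finite depth. We deduce that the quantum
homogeneous spaces of $G_q$ of finite volume have uniformly bounded volume up to
Morita equivalence. We also prove a normal subgroup theorem and character
rigidity for compact quantum groups of Kac type which are monoidally equivalent
to the adjoint form of $G_q$.
\end{abstract}

\maketitle

\section{Introduction}

A quantum homogeneous space of a compact quantum group amounts to a connected
module category over its representation category, together with an irreducible
object \cite{DY13}. For $SU_q(2)$ these module categories are weighted graphs
\cite{DY15}, so they exist in abundance. For a Drinfeld--Jimbo deformation $G_q$
of higher rank, the general structure theorems mostly concern objects coming
from the maximal torus $T$. Neshveyev and Yamashita \cite{NY16b} showed that
unitary fiber functors with the classical dimensions factor through $\repf T$.
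Hoshino \cite{Ho23} proved that equivariant correspondences between spaces
induced from $T$ are themselves induced, and classified the finite index
subgroups of $\widehat{G_q}$. He also developed a theory of module traces and
Plancherel weights. That theory applies at the opposite extreme, to tensor
functors which preserve the \emph{quantum} dimension and to module categories
with finite Plancherel weight. These are the subject of this paper.

The Drinfeld double of $G_q$ quantizes the complex group $G_{\C}$, and the objects
just named play the role of probability measure preserving actions of $G_{\C}$.
Two properties of unitary representations of $G_{\C}$ are known to survive the
quantization: property (T) in higher rank \cite{Ar17,PV15} and the Howe--Moore
property \cite{ALW18}. We show that the structure theorems for lattices and
actions in higher rank survive as well.

In the four theorems below, $G$ is a connected compact Lie group with simple Lie
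algebra of rank at least two, and $0<q<1$. A functor is called
\emph{dimension-preserving} if it preserves categorical dimensions. Our first
theorem is the counterpart of the normal subgroup theorem of Margulis \cite{Ma91}.

\begin{maintheorem}[Theorem \ref{thrm:functor}]
A dimension-preserving unitary tensor functor from $\repf G_q$ to a rigid
C*-tensor category is either fully faithful, or its image generates a fusion
category. For all but countably many $q$ it is always fully faithful.
\end{maintheorem}

For instance, suppose that the planar algebra of an extremal subfactor contains
that of the vector representation of $SU_q(n)$, where $n\ge3$. Then the two planar
algebras are equal, or the subfactor has finite depth.

Theorem 1 is a special case of an analogue of the theorem of Stuck and Zimmer
\cite{SZ94}. A \emph{tracial extension} $\cD$ of $\repf G_q$ is a tensor category
with the same objects and more morphisms, which carries a compatible trace. Its
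base $\cD(\un)$ is the algebra of bounded functions on a probability space
(Definition \ref{defn:extension}).

\begin{maintheorem}[Theorem \ref{thrm:main}]
Let $\cD$ be an ergodic tracial extension of $\repf G_q$. Then $\cD(\un)$ is
atomic. Moreover, either $\cD(\un,V)=0$ for every non-trivial irreducible $V$, or
the corner of $\cD$ at every atom is a fusion category.
\end{maintheorem}

The first assertion has no classical counterpart, and it strongly restricts
quantum homogeneous spaces. If the module category of such a space $A$ has a
module trace, we put $\vol A=\sum_i d(i)^2/d(A)^2$, where $i$ runs over the
irreducible equivariant $A$-modules. This is the total Plancherel weight of
\cite{Ho23}.

\begin{maintheorem}[Theorem \ref{thrm:volume}]
There is a constant $C$, depending only on $G$ and $q$, such that every quantum
homogeneous space of $G_q$ of finite volume is equivariantly Morita equivalent to
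one of volume at most $C$.
\end{maintheorem}

Finally we consider compact quantum groups of Kac type with the same
representation category as $G_q$. Their duals resemble cocompact lattices. For
lattices in higher rank groups, the analogue of (ii) below is due to Bekka,
Peterson and Boutonnet--Houdayer \cite{Be07,Pe14,BH21}.

\begin{maintheorem}[Corollary \ref{coro:subgroup}, Theorem \ref{thrm:character}]
Let $\G$ be a compact quantum group of Kac type which is monoidally equivalent to
$G_q$.
\begin{enumerate}
\item Every proper closed quantum subgroup of $\G$ is finite.
\item If $G$ has trivial center, every extremal tracial state on $\cO(\G)$ is
either the Haar state or comes from a finite dimensional representation.
\end{enumerate}
\end{maintheorem}

This applies to the quantum automorphism group of the Higman--Sims graph
(Example \ref{exam:HS}), whose structure is asked about in \cite{BCV25}. We do
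not determine the values of $q$ for which the finite alternatives occur; compare
the problem raised in the introduction of \cite{VV19}.

As in the work of Margulis, we obtain finiteness from amenability and property
(T). As in \cite{KV83,NY17}, amenability comes from the triviality of a Poisson
boundary. The new step is the proof of this triviality in Section 4, which takes
the place of the classical factor theorem. The category $\repf G_q$ itself has
many bounded harmonic elements, since its Poisson boundary is the quantum flag
manifold \cite{Iz02,To07}. We show that, in the presence of a single additional
morphism, the increments of a harmonic element tend to zero in all directions of
the Weyl chamber, including along its walls. The limit of its highest weight
coefficients is then invariant under every root subgroup, and this forces the
element to be constant. Section 3 introduces tracial extensions, and Section 5
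contains the proofs of the main theorems.

\section{Preliminaries}

We use \cite{NT13} for compact quantum groups and C*-tensor categories, and treat
tensor categories and functors as strict. Inner products are linear in the second
variable. We write $\cC(X)=\cC(X,X)$, and denote a standard solution of the
conjugate equations by $R_X\colon\un\to\bar X\ot X$ and
$\bar R_X\colon\un\to X\ot\bar X$. The categorical dimension is $d$ and the
categorical trace is $\Tr$. We put $\tr=d(X)^{-1}\Tr$ on $\cC(X)$, and
$\nor{a}_2=\tr(a^*a)^{1/2}$.

\subsection{Drinfeld--Jimbo deformations}

Throughout, $G$ is a connected compact Lie group with simple Lie algebra,
$0<q<1$, and $\cC=\repf G_q$. Let $P$ be the character lattice of $T$, let $Q$ be
the root lattice, and let $\rho$ be half the sum of the positive roots. We call
$G$ \emph{adjoint} if $P=Q$. For dominant $\lambda\in P$, let $V_\lambda$ be the
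irreducible representation with highest weight unit vector $\xi_\lambda$. The
notation $\lambda\to\infty$ means that $\lambda$ leaves every finite set. In
particular, $\lambda$ may stay on a wall.

The fusion rules of $\cC$ are those of $G$. Hence $X\ot Y$ and $Y\ot X$ are
unitarily equivalent. If $G$ is adjoint, every irreducible object occurs in a
tensor power of any given non-trivial object. We have $d(X)>\dim X$ for
non-trivial $X$, and
\[
 d(V_\lambda)=q^{-2(\lambda,\rho)}\prod_{\alpha>0}
 \frac{1-q^{2(\lambda+\rho,\alpha)}}{1-q^{2(\rho,\alpha)}}.
\]
With $C_0=\prod_{\alpha>0}(1-q^{2(\rho,\alpha)})^{-1}$, this gives
\begin{equation}\label{eq:cartan}
 d(V_\lambda)d(V_\mu)\le C_0^2\,d(V_{\lambda+\mu}).
\end{equation}
A function $\varphi$ on non-zero objects is \emph{affine} if $\varphi(Y)$ is the
average of the $\varphi(V_\lambda)$ with the weights
$\dim\cC(V_\lambda,Y)\,d(V_\lambda)/d(Y)$.

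One of the two standard braidings of $\cC$ has the Cartan factor
$q^{-(\cdot,\cdot)}$. Call it $\sigma$. The second legs of its quasi-$R$-matrix
either all raise or all lower weights. We choose the positive roots so that they
raise weights. Then
\[
 \sigma(v\ot\xi_\mu)=q^{-(\nu,\mu)}\,\xi_\mu\ot v
\]
for every vector $v$ of weight $\nu$. Let
$j_{\lambda,\mu}\colon V_{\lambda+\mu}\to V_\lambda\ot V_\mu$ be the isometric
intertwiner sending $\xi_{\lambda+\mu}$ to $\xi_\lambda\ot\xi_\mu$.

\begin{lemm}\label{lemm:localization}
If $v\in V_\lambda$ has weight $\lambda-\beta$, then
$j_{\lambda,\mu}^*(v\ot\xi_\mu)=q^{(\beta,\mu)}j_{\mu,\lambda}^*(\xi_\mu\ot v)$.
\end{lemm}
\begin{proof}
The intertwiners $j_{\mu,\lambda}^*\sigma$ and $j_{\lambda,\mu}^*$ are
proportional. Evaluating on $\xi_\lambda\ot\xi_\mu$ gives
$j_{\mu,\lambda}^*\sigma=q^{-(\lambda,\mu)}j_{\lambda,\mu}^*$. Now apply both
sides to $v\ot\xi_\mu$.
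\end{proof}

\subsection{Unitary half-braidings}

Let $H\in\rep G_q$ be a unitary representation, possibly infinite dimensional.
We keep the symbol $\cC$ for intertwiner spaces involving $H$. A \emph{unitary
half-braiding} on $H$ is a family of unitary intertwiners
$c_Y\colon Y\ot H\to H\ot Y$, natural in $Y\in\cC$, such that
\begin{equation}\label{eq:braid}
 c_{X\ot Y}=(c_X\ot1)(1\ot c_Y).
\end{equation}
We call $v\in\cC(\un,H)$ \emph{invariant} if $c_Y(1\ot v)=v\ot1$ for all $Y$. The
functions
\[
 Y\longmapsto\tr\big((v^*\ot1)c_Y(1\ot v)\big),\qquad v\in\cC(\un,H),
\]
are exactly the \emph{cp-multipliers} of \cite{PV15}; see \cite{NY16a,GJ16}. We
use the following two results.

\begin{thrm}[\cite{ALW18}]\label{thrm:HM}
If $G$ is adjoint and $\varphi$ is a cp-multiplier, then $\varphi(V_\lambda)$
converges as $\lambda\to\infty$.
\end{thrm}

\begin{thrm}[\cite{Ar17}]\label{thrm:T}
If $G$ has rank at least two, then $\cC$ has property (T). That is, there are
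$X\in\cC$ and $\kappa>0$ such that
\[
 \nor{v}\le\kappa\nor{c_X(1\ot v)-v\ot1}_2
\]
for every unitary half-braiding $(H,c)$ and every $v\in\cC(\un,H)$ orthogonal to
the invariant vectors.
\end{thrm}

Arano treats simply connected groups. The translation into categories, and the
passage to the kernel of a grading by a finite group, are in
\cite[Sections 5 and 6]{PV15}.

We need Theorem \ref{thrm:HM} for arbitrary matrix coefficients. The following
extension is proved in the appendix.

\begin{prop}\label{prop:decay}
Let $G$ be adjoint and let $(H,c)$ be a unitary half-braiding. Let $W,S\in\cC$,
$x\in\cC(W,H)$ and $y\in\cC(S,H)$. If $v^*y=0$ for every invariant $v$, then
\[
 \nor{(x^*\ot1)c_{V_\lambda}(1\ot y)}_2\longrightarrow0\qquad(\lambda\to\infty).
\]
\end{prop}

\section{Tracial extensions}

\subsection{Definition and examples}

An \emph{extension} of $\cC$ is a C*-multitensor category $\cD$ which has the same
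objects as $\cC$, contains $\cC$ as a tensor subcategory, and in which each
$\cD(X)$ is a von Neumann algebra. We do not add subobjects. The algebra
$\cD(\un)$ is commutative, and $z\ot1_X$ and $1_X\ot z$ are central in $\cD(X)$
for $z\in\cD(\un)$. The standard solutions of $\cC$ define partial traces
\begin{align*}
 \Tr^l_X(a)&=(R_X^*\ot1)(1\ot a)(R_X\ot1),\\
 \Tr^r_X(b)&=(1\ot\bar R_X^*)(b\ot1)(1\ot\bar R_X),
\end{align*}
which remove a leftmost and a rightmost factor $X$ respectively. Their
normalizations are $\tr^l_X$ and $\tr^r_X$. For positive $a\in\cD(X)$ we have the
Pimsner--Popa inequalities \cite[Lemma 2.7]{LR97}
\begin{equation}\label{eq:PP}
 a\le d(X)^2\,1_X\ot\tr^l_X(a),\qquad a\le d(X)^2\tr^r_X(a)\ot1_X.
\end{equation}

\begin{defn}\label{defn:extension}
A \emph{tracial extension} is an extension $\cD$ with a faithful normal state
$\tau$ on $\cD(\un)$ satisfying the following conditions.
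\begin{enumerate}
\item $\tau\circ\Tr^l_X=\tau\circ\Tr^r_X$ on $\cD(X)$. We denote this functional
by $\Tr$.
\item $\Tr(a^*b)=\Tr(ba^*)$ for $a,b\in\cD(X,Y)$.
\end{enumerate}
It is \emph{ergodic} if the scalars are the only $z\in\cD(\un)$ with
$1_X\ot z=z\ot1_X$ for all $X$. It is \emph{free} if $\cD(\un,V_\lambda)=0$ for
all $\lambda\ne0$.
\end{defn}

We define $\tr$ and $\nor{\cdot}_2$ on $\cD$ from $\Tr$ as before. If $p$ is a
minimal projection of $\cD(\un)$, the projections below $p\ot1_X\ot p$, for
$X\in\cC$, are the objects of a rigid C*-tensor category $\cD_p$ with simple unit
$p$. We call it the \emph{corner} at $p$.

\begin{exam}\label{exam:functor}
Let $\Theta\colon\cC\to\cC'$ be a dimension-preserving unitary tensor functor to a
rigid C*-tensor category with simple unit. It sends standard solutions to
standard solutions. Hence $\cD(X,Y)=\cC'(\Theta X,\Theta Y)$ is an ergodic tracial
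extension. It is free exactly when $\Theta$ is fully faithful. Its only corner
consists of the direct summands of the objects $\Theta X$.
\end{exam}

\begin{exam}\label{exam:module}
Let $\cM$ be a connected semisimple $\cC$-module category with a module trace, and
suppose that $\sum_{i\in\irr\cM}d(i)^2=1$. Let $\cD(X,Y)$ be the space of bounded
natural transformations from $X\ot-$ to $Y\ot-$. Then
$\cD(\un)=\ell^\infty(\irr\cM)$, and we give the point $i$ the mass $d(i)^2$. By
\cite[Section 4.2]{Ho23}, both functionals in (i) send $\eta\in\cD(X)$ to
$\sum_{i,j}d(i)d(j)\Tr(\eta_{ji})$, where $\eta_{ji}$ is the operator induced on
$\cM(j,X\ot i)$. Thus $\cD$ is a tracial extension. It is ergodic because $\cM$ is
connected.
\end{exam}

\begin{exam}\label{exam:ultra}
Let $(\cD_n)$ be a sequence of tracial extensions, and fix a free ultrafilter. Let
$\cD(X,Y)$ be the space of bounded sequences in $\prod_n\cD_n(X,Y)$, modulo those
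whose $2$-norm tends to zero along the ultrafilter. Each $\cD(X)$ is a tracial
ultraproduct of von Neumann algebras, and $\cD$ is a tracial extension. We call it
the \emph{ultraproduct} of the $\cD_n$.
\end{exam}

\subsection{Associated half-braidings}\label{subsection:induction}

We need the next construction in two settings.
\begin{itemize}
\item[(a)] $\cD$ is an extension, $K=\un$, and $m$ is a faithful normal state on
$\cD(\un)$.
\item[(b)] $\cD$ comes from a dimension-preserving unitary fiber functor, $K$ is
any Hilbert space, and $m$ is the usual trace on $B(K)$. Morphisms involving $K$
are just bounded operators.
\end{itemize}
Setting (b) is used only for Theorem \ref{thrm:character}.

The completions of the spaces $\cD(W,K)$ for the norm $m(xx^*)^{1/2}$ form a
contravariant C*-functor of $W\in\cC$. It is represented by some $H\in\rep G_q$.
Thus there is a natural isometry $x\mapsto\hat x$ from $\cD(W,K)$ onto a dense
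subspace of $\cC(W,H)$, where the latter has the norm $\Tr(\hat x^*\hat x)^{1/2}$.
Consider the maps
\[
 (1\ot x)s\longmapsto(1\ot\hat x)s,\qquad(x\ot1)s\longmapsto(\hat x\ot1)s,
\]
with $s$ in $\cC$. By Frobenius reciprocity, they identify $\cC(W,Y\ot H)$ and
$\cC(W,H\ot Y)$ with the completions of $\cD(W,Y\ot K)$ and $\cD(W,K\ot Y)$ for
the respective norms
\begin{equation}\label{eq:norms}
 m\big(\Tr^l_Y(aa^*)\big)^{1/2}\qquad\text{and}\qquad m\big(\Tr^r_Y(aa^*)\big)^{1/2}.
\end{equation}

Now let $\gamma_Y\in\cD(Y\ot K,K\ot Y)$ be invertible morphisms which are natural
in $Y\in\cC$ and satisfy \eqref{eq:braid}. Suppose that $a\mapsto\gamma_Ya$ carries
the first norm in \eqref{eq:norms} to the second. By the Yoneda lemma, these maps
define a unitary half-braiding $c$ on $H$.

If $\cD$ is tracial and $m=\tau$ in (a), and also in (b), both norms equal
$\Tr(a^*a)^{1/2}$. In these cases any unitary $\gamma$ is allowed, and
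\begin{equation}\label{eq:coefficient}
 \Tr\big(s(\hat x^*\ot1)c_Y(1\ot\hat y)\big)=\Tr\big(s(x^*\ot1)\gamma_Y(1\ot y)\big)
\end{equation}
for $x\in\cD(W,K)$, $y\in\cD(S,K)$ and $s\in\cC(W\ot Y,Y\ot S)$.

The basic case is a tracial extension with $K=\un$ and $\gamma_Y=1_Y$. Then
$\cC(\un,H)=L^2(\cD(\un),\tau)$, and $v$ is invariant if and only if
$1_Y\ot v=v\ot1_Y$ for all $Y$. This condition passes to the spectral projections
of $v$. So for ergodic $\cD$ the invariant vectors are the scalars.

\section{Harmonic families}

In this section $G$ is adjoint of rank at least two, $\cD$ is a tracial extension,
and $Z$ is a fixed non-trivial irreducible object of $\cC$.

\subsection{Behaviour along the walls}

Let $U\in\cC$. Let $K$ be an object of $\cC$, or a Hilbert space in setting (b).

\begin{defn}
A \emph{harmonic family} is a norm-bounded family $f_Y\in\cD(U\ot Y,K\ot Y)$,
natural in $Y$ with respect to the morphisms of $\cC$, such that
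$\tr^r_X(f_{Y\ot X})=f_Y$ for all $X,Y$. It is \emph{constant} if
$f_Y=f_\un\ot1_Y$ for all $Y$.
\end{defn}

For a harmonic family we put $\abs{f}=\sup_Y\nor{f_Y}_2$ and
\[
 \delta_f(Y,X)=\nor{f_{Y\ot X}-f_Y\ot1_X}_2^2=\nor{f_{Y\ot X}}_2^2-\nor{f_Y}_2^2.
\]
By naturality, $\nor{f_Y}_2^2$ is affine in $Y$. Hence $\delta_f$ is affine in each
variable. Since $\delta_f\ge0$ and $X\ot Y\cong Y\ot X$, we also have
\begin{equation}\label{eq:monotone}
 \nor{f_{Y\ot X}}_2\ge\max\{\nor{f_X}_2,\nor{f_Y}_2\}.
\end{equation}

We begin with families inside $\cC$. The following proposition is the only place
in this section where the rank matters.

\begin{prop}\label{prop:wall}
Let $W\in\cC$, and let $t_Y\in\cC(Y,W\ot Y)$ be a harmonic family. If
$\delta_t(V_\lambda,Z)\to0$ as $\lambda\to\infty$, then $t$ is constant.
\end{prop}
\begin{proof}
Write $t_\lambda=t_{V_\lambda}$. For fixed $X$, the irreducible summands of
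$V_\lambda\ot X$ tend to infinity with $\lambda$. Hence
$\delta_t(V_\lambda\ot X,Z)\to0$. From the identity
\[
 \delta_t(Y,X\ot Z)=\delta_t(Y,X)+\delta_t(Y\ot X,Z)
\]
we get $\delta_t(V_\lambda,Z^{\ot k})\to0$ for each $k$. Every irreducible object
occurs in some $Z^{\ot k}$, so $\delta_t(V_\lambda,X)\to0$ for all $X$. By
\eqref{eq:monotone}, $\liminf\nor{t_\lambda}_2\ge\nor{t_X}_2$. Therefore
\[
 \eps_\lambda:=\big(\abs{t}^2-\nor{t_\lambda}_2^2\big)^{1/2}\longrightarrow0,
 \qquad\delta_t(V_\lambda,X)\le\eps_\lambda^2\quad\text{for all }X.
\]

Take $X=V_\mu$, and restrict $t_{V_\lambda\ot V_\mu}-t_\lambda\ot1$ to the summand
$V_{\lambda+\mu}$. By \eqref{eq:cartan}, the restriction has norm at most
$C_0\eps_\lambda$. Put $\zeta_\lambda=t_\lambda\xi_\lambda\in W\ot V_\lambda$, so
that $\nor{\zeta_\lambda}=\nor{t_\lambda}_2$. Then
\begin{equation}\label{eq:cauchy}
 \nor{(1\ot j_{\lambda,\mu})\zeta_{\lambda+\mu}-\zeta_\lambda\ot\xi_\mu}
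 \le C_0\eps_\lambda\qquad\text{for all }\lambda,\mu.
\end{equation}
Let $w_\lambda=(1\ot\xi_\lambda^*)\zeta_\lambda\in W$. By \eqref{eq:cauchy} we have
$\nor{w_{\lambda+\mu}-w_\lambda}\le C_0\eps_\lambda$, and so
$\nor{w_\lambda-w_\mu}\le C_0(\eps_\lambda+\eps_\mu)$. Thus $w_\lambda$ converges to
some $w\in W$ as $\lambda\to\infty$.

Let $\alpha$ be a simple root. If $(\lambda,\alpha)=0$, then $\xi_\lambda$ spans a
trivial module over the Hopf $*$-subalgebra generated by $E_\alpha,F_\alpha$ and
$K_\alpha^{\pm1}$. Hence $w_\lambda=(1\ot\xi_\lambda^*)t_\lambda\xi_\lambda$ is
invariant under this subalgebra. As the rank is at least two, there are infinitely
many such $\lambda$. So $w$ is invariant under each of these subalgebras, that is,
$w\in\cC(\un,W)$.

Subtracting the constant family $w\ot1_Y$ from $t$ does not change $\delta_t$. We
may therefore assume $w=0$. Fix $\lambda$, take $\mu=2n\rho$, and apply
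$1\ot j_{\lambda,\mu}^*$ inside \eqref{eq:cauchy}. By Lemma
\ref{lemm:localization}, the contribution of
$\zeta_\lambda-w_\lambda\ot\xi_\lambda$ tends to zero as $n\to\infty$. This gives
\[
 \abs{t}=\lim_n\nor{\zeta_{\lambda+2n\rho}}\le\nor{w_\lambda}+C_0\eps_\lambda.
\]
Letting $\lambda\to\infty$, we obtain $t=0$.
\end{proof}

General harmonic families are built from those inside $\cC$.

\begin{lemm}\label{lemm:expansion}
Let $f$ be a harmonic family. There are countably many irreducible objects $W_i$,
morphisms $x_i\in\cD(U\ot W_i,K)$ and harmonic families $t^i_Y\in\cC(Y,W_i\ot Y)$
such that
\[
 f_Y=\sum_i(x_i\ot1_Y)(1_U\ot t^i_Y),
\]
with finitely many non-zero terms for each $Y$. The series converges in
$\nor{\cdot}_2$ uniformly in $Y$, and $\delta_f=\sum_i\delta_{t^i}$.
\end{lemm}
\begin{proof}
By Frobenius reciprocity and the decomposition of $Y\ot\bar Y$, the map
$x\ot t\mapsto(x\ot1)(1\ot t)$ is an isomorphism
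\[
 \bigoplus_{W\in\irr\cC}\cD(U\ot W,K)\ot\cC(Y,W\ot Y)\cong\cD(U\ot Y,K\ot Y).
\]
It is isometric for the $2$-norms. Indeed, for $t\in\cC(Y,W\ot Y)$ and
$t'\in\cC(Y,W'\ot Y)$, the morphism $\Tr^r_Y(tt'^*)$ is zero if $W\ne W'$, and is
the scalar $\Tr(t'^*t)/d(W)$ if $W=W'$.

For each $W$, the first legs of all the $f_Y$ span a subspace of $\cD(U\ot W,K)$ of
countable dimension. Choose an orthonormal algebraic basis of each of these
subspaces, and let $(x_i)$ be their union. The coefficients $t^i_Y$ are then
unique, so they inherit naturality and the harmonicity equation. They are bounded,
because $\nor{t^i_Y}=\nor{t^i_Y}_2\le\abs{f}$ for irreducible $Y$. The formula for
$\delta_f$ follows from orthonormality.

Given objects $Y_1,\dots,Y_n$, put $Y=Y_1\ot\dots\ot Y_n$. By \eqref{eq:monotone},
\[
 \sum_{i\le n}\nor{t^i_{Y_i}}_2^2\le\sum_{i\le n}\nor{t^i_Y}_2^2\le\abs{f}^2.
\]
Thus $\sum_i\abs{t^i}^2<\infty$, which proves uniform convergence.
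\end{proof}

\subsection{A Liouville criterion}

Put $Y_\lambda=V_\lambda\ot Z$. We call a sequence
$a_\lambda\in\cD(U\ot Y_\lambda,K\ot Y_\lambda)$ \emph{elementary} if
\[
 a_\lambda=(x\ot1)(1_U\ot s_\lambda)
\]
for a fixed object $W$, a fixed $x\in\cD(U\ot W,K)$, and a bounded sequence
$s_\lambda\in\cC(Y_\lambda,W\ot Y_\lambda)$. A norm-bounded sequence is \emph{tame}
if it can be approximated in $\nor{\cdot}_2$, uniformly in $\lambda$, by elementary
sequences.

Sums and compositions of elementary sequences are elementary, with $W\oplus W'$
and $W\ot W'$ in place of $W$. If $K=U$, so are adjoints, with $\bar W$ in place of
$W$, and so are images under $\tr^l_U$. The same statements for tame sequences
follow from $\nor{ab}_2\le\nor{a}_2\nor{b}$ and $\nor{ab}_2\le\nor{a}\nor{b}_2$,
which hold when $b$ is an endomorphism. We only compose in that situation. By
Lemma \ref{lemm:expansion}, the sequences $f_{Y_\lambda}$ and
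$f_{V_\lambda}\ot1_Z$ are tame for every harmonic family $f$.

The next lemma says that a tame sequence is asymptotically independent of
morphisms acting on the last factor $Z$.

\begin{lemm}\label{lemm:independence}
Let $K$ and a unitary $\gamma$ be as in \eqref{eq:coefficient}. Suppose that the
invariant vectors of the associated half-braiding are the multiples of $\hat v$,
where $v\in\cD(\un,K)$. Let $z\in\cD(Z,K\ot Z)$ satisfy $\tr((v^*\ot1)z)=0$. Then
\[
 \tr\big(a_\lambda^*(\gamma_{V_\lambda}\ot1_Z)(1_{V_\lambda}\ot z)\big)\longrightarrow0
\]
for every tame sequence $a_\lambda\in\cD(Y_\lambda,K\ot Y_\lambda)$.
\end{lemm}
\begin{proof}
We may assume that $a_\lambda=(x\ot1)s_\lambda$ is elementary. Put $S=Z\ot\bar Z$,
and write $z=(y\ot1_Z)r$ with $r=1_Z\ot R_Z$ and $y\in\cD(S,K)$. The space
$\cC(\un,S)$ is spanned by $\bar R_Z$, and
$\hat v^*\hat y\bar R_Z=\Tr((v^*\ot1)z)=0$. Hence $\hat v^*\hat y=0$.

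The morphisms
$s_\lambda'=\tr^r_Z((1\ot r)s_\lambda^*)\in\cC(W\ot V_\lambda,V_\lambda\ot S)$ are
uniformly bounded. The trace in the statement equals
\[
 d(V_\lambda)^{-1}\Tr\big(s_\lambda'(x^*\ot1)\gamma_{V_\lambda}(1\ot y)\big).
\]
By \eqref{eq:coefficient}, its absolute value is at most
$d(S)\nor{s_\lambda'}\,\nor{(\hat x^*\ot1)c_{V_\lambda}(1\ot\hat y)}_2$. This tends
to zero by Proposition \ref{prop:decay}.
\end{proof}

\begin{thrm}\label{thrm:liouville}
Let $\cD$ be ergodic, and let $f_Y\in\cD(U\ot Y)$ be a harmonic family. Put
$g_\lambda=f_{V_\lambda\ot Z}-f_{V_\lambda}\ot1_Z$. Suppose that
\[
 \tr\big(g_\lambda^*g_\lambda(1\ot b)\big)\longrightarrow0\qquad(\lambda\to\infty)
\]
for some non-zero positive $b\in\cD(Z)$. Then $f$ is constant.
\end{thrm}
\begin{proof}
Apply Lemma \ref{lemm:independence} with $K=\un$, $\gamma=1$,
$a_\lambda=\tr^l_U(g_\lambda^*g_\lambda)$ and $z=b-\tr(b)1_Z$. Together with the
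assumption, it gives $\tr(b)\nor{g_\lambda}_2^2\to0$. Thus
$\delta_f(V_\lambda,Z)\to0$. Each family $t^i$ of Lemma \ref{lemm:expansion} is
then constant by Proposition \ref{prop:wall}, and hence so is $f$.
\end{proof}

\section{Rigidity results for $G_q$}

From now on $G$ has rank at least two.

\subsection{Ergodic tracial extensions}

\begin{thrm}\label{thrm:main}
Let $\cD$ be an ergodic tracial extension of $\cC$. Then $\cD(\un)$ is atomic. If
$\cD$ is not free, then all its corners are fusion categories. If $\cD$ is free
and $G$ is adjoint, then $\cD=\cC$.
\end{thrm}

We first introduce a larger extension $\cE$. Let $\cE(U,V)$ be the space of bounded
families $f_Y\in\cD(U\ot Y,V\ot Y)$ which are natural in $Y$ with respect to
\emph{all morphisms of $\cD$}. The tensor product is determined by
\[
 (1_X\ot f)_Y=1_X\ot f_Y,\qquad(f\ot1_X)_Y=f_{X\ot Y}.
\]
We embed $\cD$ in $\cE$ as the constant families. The commutative von Neumann
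algebra $\cZ=\cE(\un)$ has a faithful family of normal states $m_Y(z)=\tr(z_Y)$.

In the next two lemmas, $G$ is adjoint and $\cD$ is ergodic and not free.

\begin{lemm}\label{lemm:amenable}
There are normal states $\psi_n$ on $\cZ$ such that
$\nor{\psi_n\circ\Tr^l_U-\psi_n\circ\Tr^r_U}\to0$ on $\cE(U)$, for every $U$.
\end{lemm}
\begin{proof}
Define normal u.c.p.\ maps $Q_X$ on $\cE(U)$ by $(Q_Xf)_Y=\tr^r_X(f_{Y\ot X})$.
They satisfy $Q_XQ_{X'}=Q_{X\ot X'}$, so they commute with each other. They also
commute with $\Tr^l_U$ and $\Tr^r_U$.

A common fixed point $f$ of the $Q_X$ is a harmonic family. Choose a non-trivial
irreducible $Z$ and a non-zero $y\in\cD(\un,Z)$. Naturality with respect to
$1_{V_\lambda}\ot y$ gives
\[
 f_{V_\lambda\ot Z}(1\ot y)=(1\ot y)f_{V_\lambda}=(f_{V_\lambda}\ot1_Z)(1\ot y).
\]
So Theorem \ref{thrm:liouville} applies with $b=yy^*$, and $f\in\cD(U)$.

The normal functional $\eta=m_\un\circ(\Tr^l_U-\Tr^r_U)$ vanishes on $\cD(U)$ by
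Definition \ref{defn:extension}. By the Hahn--Banach theorem, it lies in the closed
linear span of the functionals $\eta'\circ(\id-Q_X)$ with $\eta'$ normal and $X$
irreducible. Enumerate the irreducible objects as $X_1,X_2,\dots$, and put
\[
 Q_n=\prod_{i\le n}\frac1n\sum_{k<n}Q_{X_i}^k.
\]
Then $\nor{(\id-Q_{X_i})Q_n}\le2/n$ for $i\le n$, and so $\nor{\eta\circ Q_n}\to0$.
The states $\psi_n=m_\un\circ Q_n$ have the required property.
\end{proof}

\begin{lemm}\label{lemm:state}
There is a normal state $\psi$ on $\cZ$ such that
$\psi\circ\Tr^l_U=\psi\circ\Tr^r_U$ on $\cE(U)$, for every $U$.
\end{lemm}
\begin{proof}
Fix a non-trivial irreducible $X$. The normal state
$m=\sum_{k\ge0}2^{-k-1}m_{X^{\ot k}}$ is faithful. Put $\mathsf l=m\circ\Tr^l$ and
$\mathsf r=m\circ\Tr^r$.

The $\cZ$-valued map $\Tr^l$ is tracial on $\cE$. To see this, test it against the
functionals $m_Y(z\,\cdot\,)$ with $z\in\cZ$, and use Definition
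\ref{defn:extension} (ii). The map $\Tr^r$ is tracial as well, because
$\Tr^r_U(f)=\Tr^l_{\bar U}(f^\vee)$ and the transposition $f\mapsto f^\vee$ is a
contravariant functor. For $z\in\cZ$ we have
\[
 m_Y\big(\tr^r_U(1_U\ot z)\big)=m_{\bar U\ot Y}(z),\qquad
 m_Y\big(\tr^l_U(z\ot1_U)\big)=m_{U\ot Y}(z).
\]
Every irreducible summand of $U$ and $\bar U$ occurs in a power of $X$. So these
formulas and \eqref{eq:PP} show that each of $\mathsf l$ and $\mathsf r$ is
dominated on $\cE(U)$ by a multiple of the other.

Hence $\mathsf r=\mathsf l(h_U\,\cdot\,)$ for a positive invertible central element
$h_U\in\cE(U)$. The family $(h_U)$ is natural, since
$h_{U\oplus V}=h_U\oplus h_V$ is central. For $f\in\cE(U\ot V)$ we compute
\begin{align*}
 \mathsf r(f)=\mathsf l\big(h_U\Tr^r_V(f)\big)
 &=\mathsf r\big(\Tr^l_U((h_U\ot1)f)\big)\\
 &=\mathsf l\big((h_U\ot h_V)f\big).
\end{align*}
Thus $h_{U\ot V}=h_U\ot h_V$.

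We can now apply Subsection \ref{subsection:induction} to $\cE$, $m$ and
$\gamma_U=h_U^{-1/2}$. We obtain a unitary half-braiding $(H,c)$ with
$\cC(\un,H)=L^2(\cZ,m)$ and
\[
 d(U)\nor{c_U(1\ot v)-v\ot1}_2^2
 =\mathsf l\big(\abs{1_U\ot v-h_U^{1/2}(v\ot1_U)}^2\big).
\]
Suppose that $v\ge0$ and $\psi=m(v^2\,\cdot\,)$. The densities of
$\psi\circ\Tr^l_U$ and $\psi\circ\Tr^r_U$ with respect to $\mathsf l$ are the squares
of the central elements $1_U\ot v$ and $h_U^{1/2}(v\ot1_U)$. Since
$\abs{a-b}^2\le\abs{a^2-b^2}$ for $a,b\ge0$, the states of Lemma
\ref{lemm:amenable} give almost invariant unit vectors. By Theorem \ref{thrm:T}
there is an invariant unit vector $v$. Then $\abs{v}$ is also invariant, and we
take $\psi=m(\abs{v}^2\,\cdot\,)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:main}]
In Steps 1--3 we assume that $G$ is adjoint.

\emph{Step 1: the free case.} Frobenius reciprocity gives
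$\cD(X,Y)=\cD(\un)\ot\cC(X,Y)$. Let $Z$ be the adjoint representation. Then
$1_Z\ot z=\theta(z)\ot1_Z$ for an injective endomorphism $\theta$ of $\cD(\un)$.
Since $Z$ occurs in $Z\ot Z$, we have $\theta^2=\theta$, and hence $\theta=\id$. As
$Z$ generates $\cC$, ergodicity gives $\cD(\un)=\C$. Thus $\cD=\cC$.

\emph{Step 2: atomicity.} Suppose that $\cD$ is not free, and take $\psi$ from
Lemma \ref{lemm:state}. For $z\in\cD(\un)$, define $z^\circ\in\cZ$ by
$z^\circ_Y=1_Y\ot z$. Then $1_U\ot z^\circ=z^\circ\ot1_U$ in $\cE$. Hence, for
$z\ge0$, the functional $\psi(z^\circ\,\cdot\,)$ also takes equal values on
$\Tr^l_U(f)$ and $\Tr^r_U(f)$. Its restriction to $\cD(\un)$ therefore has a density
$b$ with respect to $\tau$ which satisfies $1_U\ot b=b\ot1_U$. By ergodicity $b$ is
a scalar, so
\begin{equation}\label{eq:product}
 \psi(z'z^\circ)=\tau(z')\psi(z^\circ),\qquad z,z'\in\cD(\un).
\end{equation}

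Let $s_X\in\cZ$ be the support of $m_X$. These projections increase to $1$ with
$X$, so we can fix $X$ with $\psi(s_X)>0$. Let $p_1,\dots,p_n$ be a partition of
unity by projections in $\cD(\un)$. Put $b_k=\tr^l_X(p_k\ot1_X)$, and let $r_k$ be
the support of $b_k$. Then $p_k\ot1_X\le1_X\ot r_k$, which means
$p_ks_X\le r_k^\circ$. By \eqref{eq:PP}, the projection $p_k\ot1_X$ is dominated by
the central element $d(X)^2\,1_X\ot b_k$. So it vanishes wherever $b_k<d(X)^{-2}$,
and therefore $r_k\le d(X)^2b_k$. As $\sum_kb_k=1$, formula \eqref{eq:product} gives
\[
 \psi(s_X)\le\sum_k\tau(p_k)\psi(r_k^\circ)\le d(X)^2\max_k\tau(p_k).
\]
This holds for every partition. Hence $\cD(\un)$ has an atom.

For an atom $p$, the algebra $\cD(Y)(1_Y\ot p)$ is finite dimensional by
\eqref{eq:PP}. So the normal homomorphism $z\mapsto z\ot1_Y\ot p$ is supported on
finitely many atoms. Let $e$ be the sum of all atoms $p'$ such that
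$p'\ot1_Y\ot p\ne0$ for some $Y$. Then $1_Y\ot e\le e\ot1_Y$ for all $Y$, and both
sides have the same trace. By ergodicity $e=1$.

\emph{Step 3: finite depth.} Let $s$ be the support of $\psi$. Comparing the
supports of $\psi\circ\Tr^l_U$ and $\psi\circ\Tr^r_U$ gives $1_U\ot s=s\ot1_U$.
Evaluating at $Y=\un$, we see that $s=(s_\un)^\circ$. Choose an atom $p\le s_\un$.
For an irreducible object $i$ of $\cD_p$, let $e_i\in\cZ$ be the family of
projections onto the $i$-isotypic components. Write $e_0$ when $i$ is the unit
object. The $e_i$ are mutually orthogonal. Moreover $\psi(e_0)>0$, because
$0\ne e_0\le p^\circ\le s$.

Represent $i$ by a projection $a\le p\ot1_U\ot p$. By Definition
\ref{defn:extension} (i), we have $\Tr^l_U(a)=\Tr^r_U(a)=d_ip$ for some $d_i>0$. The
projection $f=a\ot e_0\in\cE(U)$ has $i$-isotypic range, so $f\le(e_i\ot1_U)a$.
Hence
\[
 d_i\psi(e_0)=\psi(\Tr^l_U(f))=\psi(\Tr^r_U(f))\le d_i\psi(e_i).
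\]
Thus $\cD_p$ has at most $\psi(e_0)^{-1}$ irreducible objects.

Let $p'$ be another atom. By Step 2 there is a non-zero $J=p\ot1_Y\ot p'$. Every
irreducible object of $\cD_{p'}$ occurs in $\bar J\ot i\ot J$ for some irreducible
$i$ of $\cD_p$. So $\cD_{p'}$ is a fusion category too.

\emph{Step 4: general $G$.} Let $\cC_0\subset\cC$ be the representation category of
the adjoint form. The maps $\theta_X(z)=\tr^r_X(1_X\ot z)$ on $\cD(\un)$ satisfy
$\theta_X\theta_Y=\theta_{X\ot Y}$, so they commute. The element
$\theta_X(z)\ot1_X$ is the orthogonal projection of $1_X\ot z$ onto
$\cD(\un)\ot1_X$. Hence the common fixed points of the $\theta_Y$ with $Y\in\cC_0$
form the algebra
\[
 \mathcal A=\{z\in\cD(\un)\mid1_Y\ot z=z\ot1_Y\text{ for all }Y\in\cC_0\}.
\]
For irreducible $X$ we have $\theta_{\bar X}\theta_X=\id$ on $\mathcal A$. So
$\theta_X$ is isometric there, and $1_X\ot z=\theta_X(z)\ot1_X$ for
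$z\in\mathcal A$. In this way the finite group $P/Q$ acts ergodically on
$\mathcal A$, and $\mathcal A$ is finite dimensional.

Cutting $\cD|_{\cC_0}$ by the minimal projections $e$ of $\mathcal A$, we get ergodic
tracial extensions of $\cC_0$. So $\cD(\un)$ is atomic. Suppose that they are all
free. Then $e\cD(\un)=\C e$, and $(e\ot1)\cD(Z)\cong\cD(\un,Z\ot\bar Z)e$ is one
dimensional for every irreducible $Z\in\cC$. If $\cD(\un,Z)\ne0$, we can find $e$ and
$y\in\cD(\un,Z)$ with $y^*y=e$ and $yy^*=e\ot1_Z$. Taking traces gives $d(Z)=1$.
Thus $\cD$ is free.

Otherwise there is an atom $p$ for which only finitely many irreducible objects of
$\cD_p$ come from $\cC_0$. If $i$ and $i'$ come from the same class in $P/Q$, then
$i'$ occurs in $i\ot k$ for an irreducible $k$ coming from $\cC_0$. So $\cD_p$ is a
fusion category. The last paragraphs of Steps 2 and 3 then apply to the other atoms.
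\end{proof}

\subsection{Tensor functors and quantum homogeneous spaces}

The uniform bounds below follow from Theorem \ref{thrm:main} by compactness. The
theorem of Stuck and Zimmer is used in a similar way in \cite{ABB17}.

\begin{thrm}\label{thrm:functor}
Let $\Theta\colon\cC\to\cC'$ be a dimension-preserving unitary tensor functor to a
rigid C*-tensor category with simple unit. Let $\mathcal F$ be the category of
direct summands of the objects $\Theta X$.
\begin{enumerate}
\item Either $\Theta$ is fully faithful, or $\mathcal F$ is a fusion category.
\item If some $d(V_\lambda)$ is not a cyclotomic integer, for example if $q$ is
transcendental, then $\Theta$ is fully faithful.
\item If $\lambda\ne0$ and $\Theta V_\lambda$ contains the unit object, then
$\sum_{i\in\irr\mathcal F}d(i)^2$ is bounded by a constant depending only on $G$,
$q$ and $\lambda$.
\end{enumerate}
\end{thrm}
\begin{proof}
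Part (i) is Theorem \ref{thrm:main} for Example \ref{exam:functor}. Part (ii)
follows because dimensions in a fusion category are cyclotomic integers
\cite[Corollary 8.54]{ENO05}.

Suppose that (iii) fails, and let $\cD_n$ be the extensions given by a sequence of
functors for which the sum tends to infinity. Their ultraproduct $\cD$ satisfies
$\cD(\un)=\C$ and $\cD(\un,V_\lambda)\ne0$, so its corner is a fusion category. Let
$X\in\cC$ be an object which contains $\un$ and whose powers contain all irreducible
objects. For large $k$ we can write $1_{X^{\ot(k+1)}}=\sum_ia_ia_i^*$ with finitely
many $a_i\in\cD(X^{\ot k},X^{\ot(k+1)})$.

By \eqref{eq:PP}, the operator norm and the $2$-norm on $\cD_n(X^{\ot(k+1)})$ are
equivalent uniformly in $n$. So the corresponding sum is invertible in $\cD_n$ for
infinitely many $n$. For such $n$, every irreducible summand of $X^{\ot(k+1)}$
occurs in $X^{\ot k}$, and by induction so does every irreducible object. Then
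$\sum_id(i)^2\le d(X)^{2k}$, a contradiction.
\end{proof}

The statement on subfactors in the introduction follows from (i). Indeed, an
inclusion of subfactor planar algebras gives a dimension-preserving functor between
their even parts, whose image generates the target. The even part of the smaller
one is $\repf PSU_q(n)$.

\begin{thrm}\label{thrm:volume}
There is $C>0$, depending only on $G$ and $q$, such that every ergodic tracial
extension has an atom of mass at least $C^{-1}$. Consequently, every connected
tracial $\cC$-module category $\cM$ with finite Plancherel weight satisfies
\[
 \sum_{i\in\irr\cM}d(i)^2\le C\max_{i\in\irr\cM}d(i)^2,
\]
and every quantum homogeneous space of $G_q$ of finite volume is equivariantly
Morita equivalent to one of volume at most $C$.
\end{thrm}
\begin{proof}
Let $X$ and $\kappa$ be as in Theorem \ref{thrm:T}. By the basic case of Subsection
\ref{subsection:induction}, every ergodic tracial extension satisfies
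\[
 \nor{z-\tau(z)}_2\le\kappa\nor{1_X\ot z-z\ot1_X}_2,\qquad z\in\cD(\un).
\]
This inequality passes to ultraproducts, so an ultraproduct of ergodic extensions is
ergodic. Suppose that the mass of the largest atom of $\cD_n(\un)$ tends to zero.
Then the base of the ultraproduct has partitions of arbitrarily small mesh, so it
has no atoms. This contradicts Theorem \ref{thrm:main}.

The second assertion is the case of Example \ref{exam:module}. For the last one,
take the quantum homogeneous space which corresponds, under \cite{DY13}, to the same
module category and an irreducible object of maximal dimension.
\end{proof}

\begin{rema}
Both theorems fail in rank one. Let $q+q^{-1}=n\ge3$ be an integer. The quantum
automorphism group of $M_n(\C)$ with its trace is monoidally equivalent to
$SO_q(3)$, and it contains $PU(n)$ as an infinite proper subgroup. By \cite{DY15},
every finite connected $n$-regular bipartite graph gives a tracial module category
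over $\repf SU_q(2)$ in which all $d(i)$ are equal. In any rank, restriction to $T$
shows that the assumption on dimensions in Theorem \ref{thrm:functor} is needed.
\end{rema}

\subsection{Compact quantum groups of Kac type}

Let $\G$ be a compact quantum group of Kac type with $\repf\G\cong\cC$. Its fiber
functor $Y\mapsto H_Y$ is dimension-preserving. Let $\cD$ be the resulting tracial
extension, so that $\cD(X,Y)=B(H_X,H_Y)$.

\begin{exam}\label{exam:HS}
The quantum automorphism group of the Higman--Sims graph is of Kac type. It is
monoidally equivalent to $SO_q(5)$ for a value of $q$ determined by the golden
ratio; see \cite{RV24}, which relies on \cite{Ja92,Ku97}. Restriction to the
classical automorphism group shows that the second alternative of Theorem
\ref{thrm:functor} (i) does occur.
\end{exam}

\begin{coro}\label{coro:subgroup}
Every proper closed quantum subgroup of $\G$ is finite.
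\end{coro}
\begin{proof}
A closed quantum subgroup $\mathbb H$ is again of Kac type, so the restriction
functor is dimension-preserving. Its image generates $\repf\mathbb H$, and it is
full only if $\mathbb H=\G$. Now apply Theorem \ref{thrm:functor}.
\end{proof}

Representations of $\cO(\G)$ are the same as equivariant correspondences over
$C(\G)$, by \cite[Section 3.2]{Ho23}. We determine those which generate a finite
factor.

\begin{thrm}\label{thrm:character}
Let $G$ be adjoint. Let $N$ be a finite factor with trace $\tau_N$, generated by the
image of a unital $*$-homomorphism $\pi\colon\cO(\G)\to N$. Then either
$\tau_N\circ\pi$ is the Haar state, or $N$ is finite dimensional.
\end{thrm}
\begin{proof}
Let $u^Y=(u_{ij})\in B(H_Y)\ot N$ be the image under $\pi$ of the representation
$Y$. Since $\G$ is of Kac type, both $u^Y$ and its transpose are unitary. Hence, for
a Hilbert $N$-bimodule $K$, the formula
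\begin{equation}\label{eq:adjoint}
 \gamma_Y(e_j\ot\eta)=\sum_{i,k}u_{ik}\,\eta\,u_{jk}^*\ot e_i
\end{equation}
defines unitaries $H_Y\ot K\to K\ot H_Y$. They are natural in $Y$ and satisfy
\eqref{eq:braid}. The associated half-braiding has $\cC(\un,H)=K$, and its invariant
vectors are the $N$-central vectors.

Assume that $\tau_N\circ\pi$ is not the Haar state. Then
$y=(\id\ot\tau_N)(u^Z)$ is non-zero for some non-trivial irreducible $Z$. We take
$K=L^2(N)$, whose central vectors are the multiples of the trace vector $\hat1$. Let
$\omega$ be the vector state of $\hat1$ on $B(K)$. For $a\in B(K)$ put
\[
 a_Y=u^Y(1\ot a)u^{Y*},\qquad P_Y(a)=(\tr\ot\id)(a_Y).
\]
The maps $P_Y$ are u.c.p.\ and $N'$-bimodular, and they commute because
$P_XP_Y=P_{X\ot Y}$. A cluster point of their Ces\`aro averages is an $N'$-bimodular
u.c.p.\ projection $P_\infty$ onto their common fixed points.

Let $a$ be a self-adjoint common fixed point. Let $\iota$ denote the isometry
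$\xi\mapsto\xi\ot\hat1$. We suppress the flip which moves $K$ to the left. Then
$A_Y=a_Y\iota$ and $f_Y=\iota^*a_Y\iota$ are harmonic families. We claim that $f$ is
constant.

Put $Y_\lambda=V_\lambda\ot Z$ and $g_\lambda=f_{Y_\lambda}-f_{V_\lambda}\ot1$, which
is self-adjoint. We regard all operators as acting on $H_{V_\lambda}\ot H_Z\ot K$.
The unitary $w_\lambda=u^{V_\lambda}u^Zu^{V_\lambda*}$ satisfies
$a_{Y_\lambda}w_\lambda=w_\lambda a_{V_\lambda}$. Moreover $y$ commutes with
$a_{V_\lambda}$, and $g_\lambda$ acts trivially on $K$. Therefore
\begin{equation}\label{eq:twosides}
 (\tr\ot\omega)(g_\lambda a_{Y_\lambda}w_\lambda y^*)
 =(\tr\ot\omega)(w_\lambda y^*a_{V_\lambda}g_\lambda).
\end{equation}

Let $z=(u^Z-y)y^*\in B(H_Z)\ot N$. Then $(\tr\ot\tau_N)(z)=0$ and
$(w_\lambda-y)y^*=u^{V_\lambda}zu^{V_\lambda*}$. By \eqref{eq:adjoint},
\[
 u^{V_\lambda}zu^{V_\lambda*}\iota=(\gamma_{V_\lambda}\ot1)(1\ot z\iota),
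\]
and the same holds for $z^*$. Apply Lemma \ref{lemm:independence} to $z\iota$ and the
tame sequence $A_{Y_\lambda}g_\lambda$. Apply it also to $z^*\iota$ and the tame
sequence $(A_{V_\lambda}\ot1)g_\lambda$. It follows that replacing $w_\lambda$ by $y$
changes each side of \eqref{eq:twosides} by a quantity which tends to zero. Since
$yy^*$ commutes with $f_{V_\lambda}$, we obtain
\[
 \tr(g_\lambda^2\,yy^*)
 =\tr(g_\lambda f_{Y_\lambda}yy^*)-\tr(yy^*f_{V_\lambda}g_\lambda)\longrightarrow0.
\]
The claim now follows from Theorem \ref{thrm:liouville}.

Let $J$ be the modular conjugation, and put $v_{ij}=Ju_{ij}J\in N'$. Then
$v_{ij}\hat1=u_{ij}^*\hat1$. So the claim says that
$\sum_j\omega(v_{ij}^*av_{kj})=\delta_{ik}\omega(a)$ for every common fixed point
$a$. Hence the state $\Omega=\omega\circ P_\infty$ satisfies
\[
 \sum_j\Omega(v_{ij}^*av_{kj})=\delta_{ik}\Omega(a)\qquad\text{for all }a\in B(K).
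\]
Replacing $a$ by $v_{il}a$ and summing over $i$ gives
$\Omega(av_{kl})=\Omega(v_{kl}a)$. The restriction of $\Omega$ to $N'$ is the normal
trace. By the Cauchy--Schwarz inequality, the last identity therefore extends from
the $v_{kl}$ to all of $N'$. Thus $N'$ has a hypertrace.

By \cite{Co76}, $N$ is injective, and the coarse bimodule $L^2(N)\ot L^2(N)$ has
almost central unit vectors. These are almost invariant for \eqref{eq:adjoint}. By
Theorem \ref{thrm:T}, the coarse bimodule has a non-zero central vector. This is a
non-zero Hilbert--Schmidt operator commuting with the factor $N$, so $N$ is finite
dimensional.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:decay}}

Here $G$ is adjoint, of any rank.

\begin{lemm}\label{lemm:finite}
A finite dimensional unitary half-braiding $(B,c)$ is spanned by invariant vectors.
\end{lemm}
\begin{proof}
By naturality and \eqref{eq:braid}, there is a $*$-representation $\pi$ of
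$\cO(G_q)$ on $B$ such that $c_Y$ is the flip composed with $(\id\ot\pi)(u^Y)$, where
$u^Y$ is the unitary defining $Y$. Every finite dimensional $*$-representation of
$\cO(G_q)$ is a direct sum of evaluations at points of $T$; see \cite{So91}, or
\cite[Section 4.3]{Ho23} together with \cite[Lemma 4.10]{To07}. So $B$ is an
orthogonal sum of subspaces $B_t$, for $t\in T$, with $c_Y(v\ot b)=b\ot tv$ for
$b\in B_t$. Put $\mu=2\rho$. Then $c_{V_\mu}(\xi_\mu\ot b)=sb\ot\xi_\mu$ for a
unitary $s$ on $B$. It preserves weights, because $c_{V_\mu}$ does.

Suppose that $B$ is a non-trivial representation. Let $\nu\ne0$ be maximal among its
highest weights, and let $\alpha$ be a simple root with $(\nu,\alpha)>0$. Let $p$ and
$p'$ be the projections onto the $V_{\nu+\mu}$-isotypic components of $B\ot V_\mu$
and $V_\mu\ot B$. By maximality, only the copies of $V_\nu$ in $B$ contribute to
these components. So Lemma \ref{lemm:localization} gives
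\[
 \nor{p'(\xi_\mu\ot b)}=\nor{p(sb\ot\xi_\mu)}=q^{(\alpha,\mu)}\nor{p'(\xi_\mu\ot sb)}
\]
for $b$ of weight $\nu-\alpha$. Iterating, we get $p'(\xi_\mu\ot b)=0$. But
$\xi_\mu\ot F_\alpha\xi_\nu$ is not orthogonal to $F_\alpha(\xi_\mu\ot\xi_\nu)$, which
lies in the range of $p'$. This is a contradiction.

Hence $G_q$ acts trivially on $B$. Each $t$ with $B_t\ne0$ then acts by
intertwiners, so it is central. As $G$ is adjoint, $t$ is the identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
The half-braiding restricts to the closed span of the invariant vectors and to its
orthogonal complement. So we may assume that there are no non-zero invariant
vectors. Let $B\subset H$ be a finite dimensional subrepresentation containing the
ranges of $x$ and $y$, and let $e$ be the projection onto $B$. Put
$c^e_Y=(e\ot1)c_Y(1\ot e)$. It suffices to prove $\varphi(V_\lambda)\to0$ for the
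affine function
\[
 \varphi(Y)=d(Y)^{-1}\Tr\big((c^e_Y)^*c^e_Y\big).
\]

We first check that $\varphi$ is a cp-multiplier. Transposition with respect to
standard solutions is a unitary functor which reverses compositions and tensor
products. So $\bar c_Y=(c_{\bar Y})^\vee$ is a unitary half-braiding on $\bar H$, and
$(1\ot\bar c_Y)(c_Y\ot1)$ is one on $H\ot\bar H$. By naturality and
\eqref{eq:braid}, $c_{\bar Y}$ is obtained from $c_Y^*$ by bending the two legs $Y$.
Hence the compression of $\bar c_Y$ to $\bar B$ is obtained from $(c^e_Y)^*$ by
bending the two legs $B$. It follows that $\varphi$ is the coefficient of the vector
$\bar R_B\in\cC(\un,H\ot\bar H)$. By Theorem \ref{thrm:HM}, $\varphi(V_\lambda)$
converges to some $L$.

On the Hilbert space $L^2(\cC(H),\Tr)$, consider the contractions
\[
 P_Y(a)=\tr^r_Y\big(c_Y(1\ot a)c_Y^*\big).
\]
They satisfy $P_XP_Y=P_{X\ot Y}$ and $\varphi(Y)=\langle e,P_Y(e)\rangle$. Fix a
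non-trivial irreducible $X$. The weight of a fixed $V_\lambda$ in the average
defining $\varphi(X^{\ot k})$ is at most $d(V_\lambda)(\dim X/d(X))^k$, which tends to
zero. Therefore $\langle e,P_X^k(e)\rangle\to L$.

Suppose that $L\ne0$. By the mean ergodic theorem, $P_X$ has a non-zero positive fixed
point $a\in L^2(\cC(H),\Tr)$. Then $a\ot1$ is an orthogonal projection of
$c_X(1\ot a)c_X^*$, and the two have the same $L^2$-norm. Hence
$c_X(1\ot a)=(a\ot1)c_X$. The same holds with any $Y$ in place of $X$, since $X$
generates $\cC$. So $c$ restricts to the range of each spectral projection of $a$.
Some non-zero spectral projection has finite trace, and hence finite dimensional
range. Lemma \ref{lemm:finite} then gives a non-zero invariant vector, contrary to
our assumption. Thus $L=0$.
\end{proof}

\end{document}
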